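\documentclass[11pt]{article}
\usepackage[margin=1.1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{assumption}{Assumption}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\R}{\mathbf R}
\newcommand{\E}{\mathbf E}
\newcommand{\cX}{\mathcal X}
\newcommand{\cH}{\mathcal H}
\newcommand{\cL}{\mathcal L}
\newcommand{\cE}{\mathcal E}
\newcommand{\cP}{\mathcal P}
\newcommand{\eps}{\varepsilon}
\newcommand{\scal}[1]{\langle #1\rangle}
\DeclareMathOperator{\tr}{tr}

\begin{document}
\title{Hypoellipticity and Unique Ergodicity for a Hamiltonian PDE\\ Coupled to a Single Thermostat}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
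We consider the cubic Klein--Gordon equation on a circle or an interval, coupled to heat baths through finitely many smooth profiles, possibly just one. The noise and the friction then both have finite rank. The linearised flow neither smooths nor contracts high frequencies, so the existing theory of hypoelliptic stochastic PDEs does not apply. We prove that, under a H\"ormander bracket condition, the Gibbs measure is the only invariant measure with finite moments in a H\"older space of exponent larger than $1/3$. If the baths have different temperatures, then every invariant measure of this class produces entropy at a strictly positive rate.

The proof replaces contraction by an exact identity: in a stationary state, the mutual information between the solution and the noise grows at a rate equal to the trace of the friction. This says that no entropy is exchanged with infinitely high frequencies. The main tools are a bound on the entropy flux of a noisy observation of the solution and a H\"ormander-type theorem which is valid for rough solutions.
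\end{abstract}

\tableofcontents

\section{Introduction}

The goal of this article is to prove unique ergodicity for a stochastic PDE in which the dissipation is as degenerate as the noise. We study
\begin{equation}\label{e:main}
\partial_t^2u=\partial_x^2u-u-G(u)+\sum_{j=1}^d g_j(x)\Bigl(-\scal{g_j,\partial_tu}+\sqrt{2T_j}\,\dot W_j\Bigr),\qquad G(u)=u^3-au .
\end{equation}
Here $a\in\R$, the $g_j$ are smooth nonzero functions, the $W_j$ are independent Wiener processes, and the $T_j>0$ are temperatures. The variable $x$ ranges over the circle $\R/2\pi\mathbf Z$, or over $[0,\pi]$ with Neumann boundary conditions. In the second case, we identify functions on $[0,\pi]$ with even functions on the circle, and ``smooth'' refers to this extension. Equation \eqref{e:main} describes a Hamiltonian field, $d$ degrees of freedom of which are attached to Langevin thermostats.

Hairer and Mattingly \cite{HM06,HM11} showed that H\"ormander's bracket condition yields unique ergodicity for parabolic equations driven by finitely many Wiener processes. Their argument has two halves. The brackets allow the noise to cancel a perturbation in any finite set of directions, and the dissipation contracts all the remaining ones. For \eqref{e:main} the second half is missing. The Jacobian is a compact perturbation of an isometry of the energy space, so it contracts no subspace of finite codimension. The question is whether the brackets suffice nevertheless. In physical terms: can a nonlinear field in contact with a bath through one coordinate have a stationary state other than thermal equilibrium?

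\subsection{Ergodicity without contraction and main result}

Write $X=(u,v)$ with $v=\partial_tu$, and set $D=(1-\partial_x^2)^{1/2}$. Our phase space $\cX$ is the separable Banach space of pairs such that $u$ is continuous and $v=c+\partial_xw$, where $c\in\R$ and $w$ is continuous with mean zero. It contains the energy space $\cH=H^1\times L^2$, and \eqref{e:main} defines a Feller process on it (Proposition~\ref{p:flow}). We put
\[
\|X\|_\sigma=\|u\|_{C^\sigma}+|c|+\|w\|_{C^\sigma}.
\]
A probability measure $\nu$ on $\cX$ is called \emph{regular} if, for some $\sigma>1/3$, all moments of $\|X\|_\sigma$ under $\nu$ are finite.

Let $\mu_T^0$ be the centred Gaussian measure under which $u$ and $v$ are independent with covariances $TD^{-2}$ and $T\,\mathrm{Id}$. The Gibbs measure is
\[
\mu_T(dX)\propto \exp\Bigl(-\frac1T\int F(u)\,dx\Bigr)\mu^0_T(dX),\qquad F(u)=\frac{u^4}4-\frac{au^2}2 .
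\]
It is regular, with any $\sigma<1/2$, and it is invariant if all the $T_j$ equal $T$. Our only hypothesis is the bracket condition used in \cite{HM11} for the Ginzburg--Landau equation.

\begin{assumption}\label{a:H}
The monomials of odd degree in $g_1,\dots,g_d$ span a dense subspace of $H^1$.
\end{assumption}

On the interval, this holds with the single profile $g_1=2+\cos x$. Some condition of this kind is necessary; see Section~\ref{s:ex}. Our main result is the following.

\begin{theorem}\label{t:main}
Let Assumption~\ref{a:H} hold and let $T_1=\dots=T_d=T$. Then $\mu_T$ is the only regular invariant measure for \eqref{e:main}.
\end{theorem}

No absolute continuity with respect to $\mu_T$ is assumed. Regular measures may be carried by functions that are much smoother, or somewhat rougher, than samples of $\mu_T$. The theorem thus excludes stationary states in which the high frequencies stay cold, as well as regular states which sustain a cascade.

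Theorem~\ref{t:main} is a special case of a strict form of the second law of thermodynamics. Set $p_j=\scal{g_j,v}$. The heat flowing into the $j$th bath per unit time in a stationary state $\nu$ is
\[
J_j=\int\bigl(p_j^2-T_j\|g_j\|^2\bigr)\,d\nu ,
\]
where $\|\cdot\|$ always denotes the $L^2$ norm.

\begin{theorem}\label{t:second}
Let Assumption~\ref{a:H} hold, let the $T_j>0$ be arbitrary, and let $\nu$ be a regular invariant measure. Then $\sum_jJ_j=0$ and $\sum_jJ_j/T_j\ge0$. Equality holds if and only if all the temperatures are equal to some $T$, and in that case $\nu=\mu_T$.
\end{theorem}

Both results rest on the next identity. We write $I(\cdot\,;\cdot)$ for mutual information, that is, the relative entropy of a joint law with respect to the product of its marginals. Throughout, $W=(W_1,\dots,W_d)$ is regarded as a path on $[0,1]$.

\begin{theorem}\label{t:info}
Let Assumption~\ref{a:H} hold, let $\nu$ be a regular invariant measure, and let $X_0$ have law $\nu$ and be independent of $W$. Then
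\[
I(X_t;W)=t\sum_j\|g_j\|^2\qquad\text{for } t\in[0,1].
\]
\end{theorem}

\begin{remark}
We do not prove bounds on $\|X_t\|_\sigma$ that are uniform in time for an arbitrary initial condition. Convergence to equilibrium is therefore obtained for $\mu_T$-almost every initial condition, and otherwise only under such bounds (Corollary~\ref{c:conv}). For the same reason, we do not prove that an invariant measure exists when the temperatures differ. We do not know whether the exponent $1/3$ is sharp.
\end{remark}

\subsection{Relation to earlier work}

For finite chains of oscillators with thermostats at their ends, unique ergodicity and positivity of the entropy production were proved by Eckmann, Pillet and Rey-Bellet \cite{EPRa,EPRb}. These results rely on H\"ormander's theorem in finite dimensions. Rey-Bellet and Thomas \cite{RT} introduced a field-theoretic version of this model, in which the baths are coupled through auxiliary variables. They obtained global solutions at low regularity and the invariance of the Gibbs measure. Equation \eqref{e:main} is the Langevin form of their model.

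The ergodic theorems for nonlinear wave and Schr\"odinger equations that we know of require damping on infinitely many modes. This is the case for \cite{Mar,Tol,LMW,CFL}, and also for the recent spectral gap theorem of Liu and Lu \cite{LL}, in which the noise is degenerate. To the best of our knowledge, Theorem~\ref{t:main} is the first uniqueness theorem for a nonlinear Hamiltonian PDE with noise and friction of finite rank.

The use of entropy to identify stationary states goes back to Holley \cite{Hol}. Fritz, Funaki and Lebowitz \cite{FFL} combined it with commutator arguments for Hamiltonian lattices with noise at every site. There, translation invariance makes the entropy flux through the boundary of a box negligible in comparison with the production in the bulk. In our setting there is no bulk production, and the flux has to vanish in absolute terms. The quantity in Theorem~\ref{t:info} is the Furstenberg entropy \cite{Fur} of $\nu$. For hypoelliptic diffusions in finite dimensions, its equality with the rate of volume contraction is known; see \cite{BBPS} for the infinitesimal form.

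\subsection{How to obtain an entropy balance}

Suppose for a moment that the phase space is finite-dimensional and that $\nu$ has a density with finite entropy $h$. For a frozen noise, the flow contracts volumes at the rate $\sum_j\|g_j\|^2$. Hence $I(X_t;W)=h(X_t)-h(X_t\,|\,W)=t\sum_j\|g_j\|^2$. The Cram\'er--Rao inequality then gives $\sum_j J_j/T_j\ge0$, and its equality case leads to the Gibbs measure.

In infinite dimensions neither entropy is defined. We replace $X_t$ by a noisy observation $Y_t=U(X_t)+\xi$ of the frequencies up to $K$, where $\xi$ is a standard Gaussian vector and frequency $N$ is resolved with precision $\sqrt{N/K}$. The rate of change of $h(Y_t\,|\,W)$ can be written exactly in terms of two independent samples from the conditional law of $X_t$ given $(Y_t,W)$. Their difference is, after scaling, a difference of two standard Gaussians, \emph{whatever the measure $\nu$ may be}. This gives a commutator estimate in the spirit of DiPerna and Lions \cite{DL}, in which the entropy flux is controlled by a kind of trace norm of the linearised drift.

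For the wave equation this norm diverges logarithmically. We remove the divergence by a normal form, which plays the role of the modified energies in the theory of quasi-invariant Gaussian measures \cite{OT}. The contribution of the frequencies above $N_0$ is then $O(N_0^{-1/100})$, uniformly in $K$.

\subsection{The role of the Malliavin derivative}

The finitely many frequencies below $N_0$ contribute the expected amount, provided that $\nu$ is not concentrated transversally to any of them. This is where the brackets enter. As in \cite{HM06,HM11}, we approximate a given direction by a Malliavin derivative and integrate by parts. The remainder, which there is damped by the dissipation, is here absorbed by the observation noise.

Our solutions are rougher in time than the effect of the noise on $u$, so the brackets cannot be extracted by a lemma of Norris type. Instead, we use the entropy bound a first time to show that $I(X_1;W)$ is finite. This allows us to vary the past noise while keeping the present state fixed. The brackets are then produced by fast controls, in the manner of Agrachev and Sarychev \cite{AS}.

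\subsection{Structure of the article}

Section~\ref{s:setup} contains the functional setting and the energy balance. In Section~\ref{s:flux} we bound the entropy flux. Section~\ref{s:hor} contains the H\"ormander-type theorem and the proof of Theorem~\ref{t:info}. Theorems~\ref{t:main} and~\ref{t:second} are proved in Section~\ref{s:gibbs}, and Section~\ref{s:ex} gives examples and consequences.

\section{Functional analytic setup}\label{s:setup}

We fix a regular invariant measure $\nu$ and a corresponding exponent $\sigma$, which we may take in $(1/3,1/2)$. Expectations of functions of $X$ are taken with respect to $\nu$. With $\Gamma=\sum_jg_j\scal{g_j,\cdot}$, the equation reads
\begin{equation}\label{e:system}
du=v\,dt,\qquad dv=-\bigl(D^2u+G(u)+\Gamma v\bigr)dt+\sum_j\sqrt{2T_j}\,g_j\,dW_j .
\end{equation}

\subsection{Frequency decompositions and test functions}

We denote by $f_k$ the coefficients of $f$ in the real orthonormal Fourier basis $(e_k)$, and we set $\scal k=(1+k^2)^{1/2}$. The letters $N,N',N_0,K,M$ stand for powers of two. Let $P_N$ be the orthogonal projection onto the frequencies $N-1\le|k|<2N-1$, and let $P_{\le N}=\sum_{N'\le N}P_{N'}$.

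For an integer $L\geq 1$, let $S_L$ be the Fej\'er mean of order $L$. It is the convolution with an even probability density, and its range consists of frequencies $|k|<L$. The following bounds are standard:
\begin{gather}
\|P_Nu\|\le CN^{-\sigma}\|X\|_\sigma,\qquad \|P_Nv\|\le CN^{1-\sigma}\|X\|_\sigma,\label{e:LP}\\
\|f-S_Lf\|_\infty\le CL^{-\sigma}\|f\|_{C^\sigma},\qquad\|S_Lv\|_\infty\le CL^{1-\sigma}\|X\|_\sigma .\label{e:Fejer}
\end{gather}
Expanding $u^n$ to second order around $S_Lu(x)$ gives the commutator bound of Constantin, E and Titi \cite{CET},
\begin{equation}\label{e:CET}
\|S_L(u^n)-(S_Lu)^n\|_\infty\le C_nL^{-2\sigma}\|X\|_\sigma^n .
\end{equation}

Let $\cP$ be the algebra of smooth functions of finitely many variables $\scal{h,u}$ and $\scal{h,v}$, with $h$ smooth, all of whose derivatives grow at most polynomially. We write $\partial_h$ and $\nabla_h$ for the derivatives in the directions $(h,0)$ and $(0,h)$. On $\cP$, the generator of \eqref{e:system} is
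\begin{equation}\label{e:gen}
\cL+\sum_j\bigl(T_j\nabla_{g_j}^2-p_j\nabla_{g_j}\bigr),\qquad\text{where}\quad \cL=\partial_v-\nabla_{D^2u+G(u)}
\end{equation}
is the Liouville operator.

\subsection{The flow and the Gibbs measure}

\begin{proposition}\label{p:flow}
For every $x\in\cX$ and every continuous path $W$ with $W(0)=0$, equation \eqref{e:system} has a unique solution $X\in C([0,1],\cX)$ with $X_0=x$, and also a unique solution with $X_1=x$. In both cases, the map $(x,W)\mapsto X$ is real-analytic and bounded on bounded sets. If all the $T_j$ equal $T$, then $\mu_T$ is invariant.
\end{proposition}

\begin{proof}
By d'Alembert's formula, the free wave equation generates a strongly continuous group on $\cX$. The same is true after adding the mass term, which is a bounded perturbation. Let $z$ be the solution, with the given data, of the equation obtained by dropping $G$ and $\Gamma$. It is a bounded linear function of $(x,W)$.

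The remainder $y=u-z$ has zero data and solves $\ddot y+D^2y+G(y+z)+\Gamma(\dot y+\dot z)=0$, which is locally well-posed in $\cH$. As in \cite{BT}, the energy
$E=1+\frac12\|\dot y\|^2+\frac12\|Dy\|^2+\frac14\int y^4$
satisfies
\[
|\dot E|\le C(z)\|\dot y\|\bigl(1+\|y^2\|+\|\dot y\|\bigr)\le C(z)E .
\]
This gives global bounds in both directions of time. Analyticity follows from the implicit function theorem applied to Duhamel's formula.

Now replace $G(u)$ by $S_LG(S_Lu)$ and $g_j$ by $S_Lg_j$. The frequencies below $L$ then form a finite-dimensional Langevin system, and the others evolve freely. Hence the probability measure proportional to $\exp(-\frac1T\int F(S_Lu))\mu_T^0$ is invariant. As $L\to\infty$, these measures converge to $\mu_T$ in total variation. The solutions converge pathwise, since the energy bound above is uniform in $L$.
\end{proof}

\begin{lemma}\label{l:energy}
One has $\sum_jJ_j=0$.
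\end{lemma}

\begin{proof}
Apply the generator to $\frac12\|S_Lv\|^2+\frac12\|DS_Lu\|^2+\int F(S_Lu)$. By invariance,
\[
\E\scal{S_Lv,G(S_Lu)-S_LG(u)}=\sum_j\E\bigl(\scal{S_L^2g_j,v}p_j-T_j\|S_Lg_j\|^2\bigr).
\]
The left side is $O(L^{1-3\sigma})$ by \eqref{e:Fejer} and \eqref{e:CET}. The right side converges to $\sum_j J_j$.
\end{proof}

\section{The entropy flux}\label{s:flux}

This section does not use Assumption~\ref{a:H}.

\subsection{A normal form}

Set $L=L_N=\lceil N^{1/20}\rceil$. Fix a smooth function $\varrho$ which equals $1$ on $[0,1]$ and $0$ on $[2,\infty)$, and define
\[
V_N(u)=G'(S_Lu),\qquad \Theta_N(u)=\tfrac12\,\varrho\bigl(\|P_{\le N}u\|^2/L^2\bigr)\,P_N\bigl(V_N(u)\,P_Nu\bigr).
\]
The map $\Theta_N$ depends only on $P_{\le N}u$. On the support of the cutoff, one has $\|P_Nu\|\le CL$ and $\|S_Lu\|_\infty\le CL^{3/2}$. Therefore its derivatives, as a map from $L^2$ to itself, satisfy
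\begin{equation}\label{e:Theta}
\|\Theta_N'(u)\|+\|\Theta_N''(u)\|\le CL^3\le CN^{1/4}\qquad\text{for all }u .
\end{equation}

Given a threshold $N_0$, we redefine $\Theta_N=0$ for $N\le N_0$, and we set
\[
\Theta=\sum_N\Theta_N,\qquad \tilde u=u+D^{-2}\Theta(u).
\]
We always take $N_0$ larger than a suitable constant $N_*$. By \eqref{e:Theta}, $D^{-2}\Theta'(u)$ then has norm at most $1/2$, both on $L^2$ and on $H^1$. In particular, $u\mapsto\tilde u$ is injective, and $P_{\le N}u\mapsto P_{\le N}\tilde u$ is bi-Lipschitz in $L^2$ with constant $2$.

For $K\ge N_0$, the observed signal is the finite-dimensional vector
\[
U(X)=\sum_{N\le K}\sqrt{K/N}\,\bigl(DP_N\tilde u,\;P_Nv\bigr)\in L^2\times L^2 .
\]
By \eqref{e:system}, $dU(X_t)=B(X_t)\,dt+\Sigma\,dW$, where $\Sigma$ is a constant matrix and
\[
B(X)=\sum_{N\le K}\sqrt{K/N}\,\Bigl(DP_Nv+D^{-1}\Theta_N'(u)v,\;\Theta_N(u)-P_N\bigl(D^2\tilde u+G(u)+\Gamma v\bigr)\Bigr).
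\]
Given two states $X$ and $\bar X=(\bar u,\bar v)$, we write $\delta f=f(X)-f(\bar X)$, and we define
\[
\Phi(X,\bar X)=\scal{\delta U,\delta B}.
\]

\subsection{An exact formula for the information}

Let $X_t$ be the stationary solution. Let $\xi$ be a standard Gaussian vector in the range of $P_{\le K}\times P_{\le K}$, independent of $(X_0,W)$, and set $Y_t=U(X_t)+\xi$. For each fixed $t$, let $(\bar X_t,\bar\xi)$ be a conditionally independent copy of $(X_t,\xi)$ given $(Y_t,W)$. The two copies are exchangeable and produce the same observation, so that
\begin{equation}\label{e:replica}
U(X_t)-U(\bar X_t)=\bar\xi-\xi .
\end{equation}

\begin{lemma}\label{l:formula}
One has $I(Y_t;W)=-\frac12\int_0^t\E\,\Phi(X_s,\bar X_s)\,ds$.
\end{lemma}

\begin{proof}
The process $\hat U_t=U(X_t)-\Sigma W(t)$ is $C^1$, with derivative $B=B(X_t)$. Let $\gamma$ be the standard Gaussian density, and set
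\[
\rho_t(y)=\E\bigl(\gamma(y-\hat U_t)\,\big|\,W\bigr),\qquad h_t=-\E\int\rho_t\log\rho_t\,dy .
\]
Then $h_t$ is the conditional differential entropy of $Y_t$ given $W$. Since $Y_t$ has the law of $Y_0$, which is independent of $W$, we have $I(Y_t;W)=h_0-h_t$.

Jensen's inequality gives $|\log\rho_t(y)|\le C+\E(|y-\hat U_t|^2\,|\,W)$, and $\hat U_t$ and $B$ have moments of all orders. We may thus differentiate under the integral. Using Gaussian integration by parts and the identity $\nabla\log\rho_t(\hat U_t+\xi)=-\E(\xi\,|\,Y_t,W)$, we obtain
\[
\dot h_t=-\E\bigl(\scal{B,\xi}\log\rho_t(\hat U_t+\xi)\bigr)=\E\scal{B,\E(\xi\,|\,Y_t,W)}=\E\scal{B,\bar\xi}.
\]
As $B$ is independent of $\xi$, this equals $\E\scal{B,\bar\xi-\xi}=\E\scal{B,\delta U}$. By exchangeability, it equals $\frac12\E\Phi$.
\end{proof}

\subsection{The bound on the flux}

Set $V=u^2+u\bar u+\bar u^2-a$, so that $\delta G=V\delta u$. For $Z=(Z^u,Z^v)$, define a symmetric operator $A(V)$ by
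\[
\scal{Z,A(V)Z}=-\sum_{N,N'\le N_0}\sqrt{N'/N}\,\bigl\langle P_NZ^v,\;VD^{-1}P_{N'}Z^u+\Gamma P_{N'}Z^v\bigr\rangle .
\]
It acts only on the frequencies in the range of $P_{\le N_0}$, and it does not depend on $K$. The term containing $V$ is off-diagonal, so that
\begin{equation}\label{e:trace}
\tr A(V)=-\sum_j\|P_{\le N_0}g_j\|^2 .
\end{equation}

The following deterministic estimate is the main technical result of this article.

\begin{proposition}\label{p:flux}
Let $Z=\delta U$, $\eps=10^{-3}$, and
\[
\lambda=1+\|X\|_\sigma+\|\bar X\|_\sigma+\max_k\,\scal k^{-\eps}\bigl(|Z_k^u|+|Z_k^v|\bigr).
\]
There is a constant $C$, independent of $K\geq N_0\geq N_*$, such that
\[
\bigl|\Phi(X,\bar X)-\scal{Z,A(V)Z}\bigr|\le C\lambda^CN_0^{-1/100},\qquad \|\delta u\|_\infty\le C\lambda^CK^{-1/60}.
\]
\end{proposition}

\begin{proof}
We write $\alpha\lesssim\beta$ for $\alpha\le C\lambda^C\beta$.

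\emph{Step 1: bounds on the differences.} Let $N\le K$. The definition of $\lambda$ gives $\|P_{\le N}\delta\tilde u\|\lesssim N^\eps K^{-1/2}$, and the bi-Lipschitz property gives the same bound for $P_{\le N}\delta u$. By \eqref{e:Theta},
\begin{equation}\label{e:tilde}
\|P_N(\delta u-\delta\tilde u)\|\lesssim N^{\eps-7/4}K^{-1/2}.
\end{equation}
Hence, for $k$ in the $N$th block,
\begin{equation}\label{e:modes}
|\delta u_k|\lesssim N^{\eps-1/2}K^{-1/2},\qquad|\delta v_k|\lesssim N^{\eps+1/2}K^{-1/2}.
\end{equation}
In particular,
\begin{equation}\label{e:blocks}
\|P_N\delta u\|+\|P_N\delta\tilde u\|\lesssim N^\eps K^{-1/2},\qquad\|P_N\delta v\|\lesssim N^{1+\eps}K^{-1/2}.
\end{equation}
For $L=L_N$, we also get
\begin{equation}\label{e:low}
\|S_L\delta u\|_\infty\lesssim LK^{-1/2},\qquad\|S_L\delta v\|_\infty\lesssim L^2K^{-1/2}.
\end{equation}
Taking $N=K$ and using \eqref{e:Fejer} yields $\|\delta u\|_\infty\lesssim L_KK^{-1/2}+L_K^{-1/3}\lesssim K^{-1/60}$. This is the second claim.

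\emph{Step 2: decomposition.} The terms coming from the free equation cancel in $\Phi$, leaving
\begin{equation}\label{e:Phi}
\Phi=\sum_{N\le K}\frac KN\Bigl(\bigl\langle P_N\delta\tilde u,\delta(\Theta_N'(u)v)\bigr\rangle+\bigl\langle P_N\delta v,\;\delta\Theta_N-V\delta u-\Gamma\delta v\bigr\rangle\Bigr).
\end{equation}
In the last two terms we insert $\delta u=\sum_{N'} P_{N'}\delta u$ and $\delta v=\sum_{N'} P_{N'}\delta v$, and we set $M=\max(N,N')$. The terms with $M\le N_0$ add up to $\scal{Z,A(V)Z}$. For a given $M>N_0$ there are $O(\log M)$ terms, so it suffices to bound each of them, after the grouping in Step 4, by $M^{-1/80}$.

Since the $g_j$ are smooth, $\|P_N\Gamma P_{N'}\|\le CM^{-10}$. The terms containing $\Gamma$ are therefore $\lesssim M^{-1}$, by \eqref{e:blocks} when $N'\le K$, and by \eqref{e:blocks} and \eqref{e:LP} when $N'>K$.

\emph{Step 3: different blocks.} Consider $\frac KN\scal{P_N\delta v,VP_{N'}\delta u}$ with $N\ne N'$ and $M>N_0$. Set $\ell=\lceil M^{3/5}\rceil$ and split $V=(V-S_\ell V)+S_\ell V$.

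The first part satisfies $\|V-S_\ell V\|_\infty\lesssim M^{-1/5}$. If $N'\le K$, its contribution is $\lesssim M^{2\eps-1/5}$ by \eqref{e:blocks}. If $N'>K$, we use $\|P_{N'}\delta u\|\lesssim M^{-1/3}$ instead, and obtain
\[
K^{1/2}N^\eps M^{-1/5}M^{-1/3}\le M^{\eps-1/30}.
\]

The second part contains only frequencies below $\ell$. It therefore contributes only if the two blocks are adjacent, and then only through $O(\ell)$ modes of each block. If $N'\le K$, \eqref{e:modes} bounds its contribution by $\ell M^{2\eps-1}\lesssim M^{2\eps-2/5}$. Otherwise $N=K$ and $N'=2K$, and the bound is $\ell^{1/2}K^\eps K^{-1/3}\lesssim M^{\eps-1/30}$.

\emph{Step 4: equal blocks.} What remains of \eqref{e:Phi} is the sum over $N_0<N\le K$ of
\[
\Phi_N=\frac KN\Bigl(\bigl\langle P_N\delta\tilde u,\delta(\Theta_N'(u)v)\bigr\rangle+\bigl\langle P_N\delta v,\;\delta\Theta_N-VP_N\delta u\bigr\rangle\Bigr).
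\]
By \eqref{e:Theta}, \eqref{e:LP} and \eqref{e:blocks}, we always have $|\Phi_N|\lesssim N^C$. Suppose that $\|u\|\ge L$ or $\|\bar u\|\ge L$. Then $N\le C\lambda^{20}$, so this crude bound already gives $|\Phi_N|\lesssim N^{-1}$.

We may thus assume that the cutoff equals $1$ near both $u$ and $\bar u$. Then
\[
\Theta_N'(u)v=\tfrac12P_N\bigl(V_NP_Nv+\dot V_NP_Nu\bigr),\qquad \dot V_N=6\,S_Lu\,S_Lv .
\]
By \eqref{e:Fejer} and \eqref{e:low},
\[
\|V_N\|_\infty\lesssim1,\qquad\|\dot V_N\|_\infty\lesssim L,\qquad\|\delta V_N\|_\infty+\|\delta\dot V_N\|_\infty\lesssim L^2K^{-1/2}.
\]
Together with \eqref{e:LP} and \eqref{e:blocks}, this gives
\begin{align*}
\bigl\|\delta(\Theta_N'(u)v)-\tfrac12P_N(V_N(u)P_N\delta v)\bigr\|&\lesssim L^2K^{-1/2}N^{2/3},\\
\bigl\|\delta\Theta_N-\tfrac12P_N(V_N(u)P_N\delta u)\bigr\|&\lesssim L^2K^{-1/2}N^{-1/3}.
\end{align*}
These errors contribute $\lesssim L^2N^{\eps-1/3}\lesssim N^{-1/5}$ to $\Phi_N$. By \eqref{e:tilde}, replacing $\delta\tilde u$ by $\delta u$ in the remaining term costs $\lesssim N^{-1}$. Multiplication by $V_N(u)$ is symmetric, so the two main terms are equal, and
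\[
\Bigl|\Phi_N-\frac KN\bigl\langle P_N\delta v,(V_N(u)-V)P_N\delta u\bigr\rangle\Bigr|\lesssim N^{-1/5}.
\]
Finally, $\|V_N(u)-V\|_\infty\lesssim\|u-S_Lu\|_\infty+\|\delta u\|_\infty\lesssim N^{-1/60}$. By \eqref{e:blocks}, we conclude that $|\Phi_N|\lesssim N^{2\eps-1/60}$, as required.
\end{proof}

We apply the proposition to $(X_s,\bar X_s)$. Both states have law $\nu$, and by \eqref{e:replica} each coordinate of $Z$ is a difference of two standard Gaussians. All moments of $\lambda$ are therefore bounded, uniformly in $K$, $N_0$ and $s$. This gives
\begin{equation}\label{e:flux}
\bigl|\E\,\Phi(X_s,\bar X_s)-\E\scal{Z,A(V)Z}\bigr|\le CN_0^{-1/100},
\end{equation}
and $\E|\Phi(X_s,\bar X_s)|\le C(N_0)$.

\begin{corollary}\label{c:finite}
For every $N_0\geq N_*$, one has $I(X_t;W)=\lim_{K\to\infty}I(Y_t;W)<\infty$. In particular, the law of $(X_t,W)$ is absolutely continuous with respect to the product of $\nu$ and Wiener measure.
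\end{corollary}

\begin{proof}
The data processing inequality gives $I(Y_t;W)\le I(X_t;W)$. Conversely, $\sum_{N\le K}\sqrt{N/K}\,P_NY_t$ converges in probability, in $H^{-2}\times H^{-2}$, to $(D\tilde u_t,v_t)$, which determines $X_t$. Relative entropy is jointly lower semicontinuous under weak convergence, so $I(X_t;W)\le\liminf_K I(Y_t;W)$. The right side is finite by Lemma~\ref{l:formula} and the bound on $\E|\Phi|$.
\end{proof}

\section{A H\"ormander-like theorem for rough solutions}\label{s:hor}

From now on, Assumption~\ref{a:H} is in force. In finite dimensions, H\"ormander's theorem shows that $\nu$ has a density. The following statement is the substitute that we need. It is modelled on the description of the tangent directions of a measure through Lipschitz functions, for which see \cite{AM}.

\begin{theorem}\label{t:hor}
Let $f_n$ be $C^1$ functions of finitely many Fourier modes of $X$, such that $\sup|f_n|\to0$ and $\sup_{n,X}\|f_n'(X)\|_{\cH^*}<\infty$. Then $\int f_n'(X)Q(X)\,\nu(dX)\to0$ for every $Q\in L^1(\nu;\cH)$.
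\end{theorem}

\begin{proof}
It suffices to show that every weak limit point $\psi$ of $(f_n')$ in $L^2(\nu;\cH^*)$ vanishes. We pass to a subsequence converging to $\psi$.

\emph{Step 1: integration by parts.} Let $h$ be a Cameron--Martin path, and let $\mathcal D_hX_1\in\cH$ be the derivative of $X_1$ when $W$ is varied in the direction $h$. Let $\theta(X_0,W)$ be a Lipschitz function with bounded support. Gaussian integration by parts gives
\[
\E\bigl(\theta\,f_n'(X_1)\mathcal D_hX_1\bigr)=\E\Bigl(f_n(X_1)\Bigl(\theta\int_0^1\dot h\cdot dW-\mathcal D_h\theta\Bigr)\Bigr)\longrightarrow0 .
\]
Since $\theta\,\mathcal D_hX_1$ is bounded in $\cH$ and $X_1$ has law $\nu$, the left side converges to $\E(\theta\,\psi(X_1)\mathcal D_hX_1)$. As $\theta$ is arbitrary and the Cameron--Martin space is separable, it follows that, almost surely, $\psi(X_1)\mathcal D_hX_1=0$ for all $h$.

The friction takes its values in the span of the $g_j$, so it can be absorbed into $h$. The vectors $\mathcal D_hX_1$ therefore include the values $(y_1,\dot y_1)$ of all solutions of
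\[
\ddot y+D^2y+G'(u)y=\sum_jk_j(s)g_j,\qquad y_0=\dot y_0=0,\qquad k\in L^2([0,1],\R^d).
\]
Write $\psi(X_1)(y,\dot y)=\scal{\chi_1,\dot y}-\scal{\dot\chi_1,y}$ with $(\chi_1,\dot\chi_1)\in L^2\times H^{-1}$. Let $\chi$ be the solution of
\begin{equation}\label{e:adjoint}
\ddot\chi+D^2\chi+G'(u)\chi=0
\end{equation}
with these terminal data. Then $\psi(X_1)(y_1,\dot y_1)=\sum_j\int_0^1k_j(s)\scal{g_j,\chi_s}\,ds$. Hence, almost surely,
\begin{equation}\label{e:perp}
\scal{g_j,\chi_s}=0\qquad\text{for all }j\text{ and all }s\in[0,1].
\end{equation}

\emph{Step 2: varying the past.} By Proposition~\ref{p:flow}, we can regard $u$ and $\chi$ as functions of $(X_1,W)$. By Corollary~\ref{c:finite}, for $\nu$-almost every value $x$ of $X_1$, the set of paths $W$ for which \eqref{e:perp} holds has positive Wiener measure. Fix such an $x$.

The map $W\mapsto\scal{g_j,\chi_s}$ is real-analytic on path space. A real-analytic function $f\not\equiv0$ vanishes only on a Wiener null set (compare \cite{AKSS}). Indeed, let $E_n$ be an increasing sequence of finite-dimensional subspaces of the Cameron--Martin space with dense union. For every $W$, there is an $n$ such that $f\not\equiv0$ on $W+E_n$, and the claim follows from Fubini's theorem. Consequently, \eqref{e:perp} holds for \emph{every} continuous path $W$.

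Absorbing the friction into $W$ once more, we see that \eqref{e:perp} holds whenever $u$ is the solution, with terminal state $x$, of
\[
\ddot u+D^2u+G(u)=\sum_j\ddot c_j(s)\,g_j ,
\]
where the control $c\in C^1([0,1],\R^d)$ satisfies $c(1)=\dot c(1)=0$.

\emph{Step 3: brackets.} Let $\cE$ be the space of smooth functions $h$ such that $\scal{h,\chi_s}=0$ for all $s$ and all controls. It contains the $g_j$. If $h\in\cE$, then \eqref{e:adjoint} gives
\begin{equation}\label{e:bracket}
\scal{D^2h+G'(u_s)h,\chi_s}=0
\end{equation}
for all $s$ and all controls.

Write $u=\hat u+c\cdot g$, where $c\cdot g=\sum_jc_jg_j$. Then
\[
\partial_s^2\hat u+D^2\hat u=-c\cdot D^2g-G(\hat u+c\cdot g),
\]
an equation that contains no derivative of $c$. The energy estimate of Proposition~\ref{p:flow} bounds $\hat u$ in terms of $\sup|c|$. By Gronwall's lemma, if a bounded sequence of controls converges almost everywhere, then $\hat u$ converges uniformly and $\chi$ converges in $C([0,1],L^2)$.

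Fix a control $c$, a time $s<1$ and a vector $b\in\R^d$. Add to $c$ a bump which equals $b$ at time $s$ and whose support shrinks to $\{s\}$. Passing to the limit in \eqref{e:bracket} yields
\[
\scal{D^2h+G'(u_s+b\cdot g)h,\chi_s}=0\qquad\text{for all }b\in\R^d,
\]
where $u$ and $\chi$ correspond to the original control. The part of this expression that is quadratic in $b$ shows that $g_ig_jh\in\cE$ for all $i,j$. Thus $\cE$ contains all odd monomials. By Assumption~\ref{a:H}, $\chi\equiv0$, and so $\psi(x)=0$.
\end{proof}

We deduce that, at high resolution, the observation reveals nothing about any fixed coordinate of the observation noise.

\begin{lemma}\label{l:score}
Fix $s$ and $N_0$, and let $\xi_k$ be a coordinate of $\xi$ with frequency in a block $N\le N_0$. Then $\E(\xi_k\,|\,Y_s,W)\to0$ in $L^2$ as $K\to\infty$.
\end{lemma}

\begin{proof}
Let $\mathsf s_K(Y_s,W)$ be the sign of $\E(\xi_k\,|\,Y_s,W)$. For fixed $W$, define
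\[
f_K(X)=K^{-1/2}\int\mathsf s_K\bigl(U(X)+\xi,W\bigr)\gamma(\xi)\,d\xi .
\]
Then $|f_K|\le K^{-1/2}$ and
\[
f_K'(X)Q=K^{-1/2}\int\mathsf s_K\bigl(U(X)+\xi,W\bigr)\scal{\xi,U'(X)Q}\,\gamma(\xi)\,d\xi .
\]
Since $\|U'(X)Q\|\le2\sqrt K\|Q\|_\cH$, the sequence $f_K$ satisfies the hypotheses of Theorem~\ref{t:hor}.

If $\xi_k$ belongs to the second component, set $Q=\sqrt N(0,e_k)$. If it belongs to the first, set
\[
Q(X)=\sqrt N\bigl((1+D^{-2}\Theta'(u))^{-1}D^{-1}e_k,\,0\bigr).
\]
In both cases, $Q$ is bounded in $\cH$, it does not depend on $K$, and $\scal{\xi,U'(X)Q(X)}=\sqrt K\xi_k$. Denoting by $\nu^W$ the conditional law of $X_s$ given $W$, we obtain
\[
\E\bigl(|\E(\xi_k\,|\,Y_s,W)|\;\big|\;W\bigr)=\int f_K'Q\,d\nu^W .
\]
By Corollary~\ref{c:finite}, $\nu^W\ll\nu$ almost surely. The right side therefore tends to $0$ by Theorem~\ref{t:hor}, applied to $Q\,d\nu^W/d\nu$. Dominated convergence gives convergence in $L^1$, and the uniform bound on fourth moments upgrades this to $L^2$.
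\end{proof}

\begin{proof}[Proof of Theorem~\ref{t:info}]
Fix $s$ and $N_0$, and let $K\to\infty$. The potential $V$ is symmetric in the two copies, so exchangeability and \eqref{e:replica} give
\[
\tfrac12\E\scal{Z,A(V)Z}=\E\scal{\xi,A(V)\xi}-\E\scal{\xi,A(V)\bar\xi}.
\]
By the second bound in Proposition~\ref{p:flux}, replacing $V$ by $G'(u_s)$ changes the right side by $o(1)$. After this replacement, the matrix is independent of $\xi$, so the first term equals the trace \eqref{e:trace}. In the second term, conditional independence allows us to replace $\bar\xi$ by $\E(\xi\,|\,Y_s,W)$. This term then tends to $0$ by Lemma~\ref{l:score}.

Combining this with Lemma~\ref{l:formula}, \eqref{e:flux}, Corollary~\ref{c:finite} and dominated convergence in $s$, we find that
\[
\Bigl|I(X_t;W)-t\sum_j\|P_{\le N_0}g_j\|^2\Bigr|\le CN_0^{-1/100}.
\]
It remains to let $N_0\to\infty$.
\end{proof}

\section{Identification of the Gibbs measure}\label{s:gibbs}

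For $T>0$, let $\cE_T$ be the space of smooth functions $h$ such that
\begin{equation}\label{e:IBPv}
T\,\E\nabla_h\varphi=\E\bigl(\scal{h,v}\varphi\bigr)\qquad\text{for all }\varphi\in\cP .
\end{equation}

\subsection{From information to integration by parts}

\begin{proposition}\label{p:Clausius}
One has $\sum_jJ_j/T_j\ge0$. If equality holds, then $g_j\in\cE_{T_j}$ for every $j$, and
\begin{equation}\label{e:Liouville}
\E\,\cL\varphi=0\qquad\text{for all }\varphi\in\cP .
\end{equation}
\end{proposition}

\begin{proof}
Let $f\in\cP^d$. Under the product of $\nu$ and Wiener measure, the function $\exp(f(X)\cdot W(t)-\frac t2|f(X)|^2)$ has mean one. The variational inequality for relative entropy therefore gives
\[
I(X_t;W)\ge\E\bigl(f(X_t)\cdot W(t)\bigr)-\frac t2\,\E|f|^2 .
\]
By It\^o's formula, $\E(f_j(X_t)W_j(t))=t\sqrt{2T_j}\,\E\nabla_{g_j}f_j+O(t^{3/2})$. Using Theorem~\ref{t:info} and letting $t\to0$, we obtain
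\[
\sum_j\Bigl(\sqrt{2T_j}\,\E\nabla_{g_j}f_j-\tfrac12\E f_j^2\Bigr)\le\sum_j\|g_j\|^2 .
\]
With the choice $f_j=\sqrt{2/T_j}\,(p_j+\varphi_j)$, this becomes
\[
\sum_j\frac1{T_j}\,\E\bigl(2T_j\nabla_{g_j}\varphi_j-2p_j\varphi_j-\varphi_j^2\bigr)\le\sum_j\frac{J_j}{T_j}.
\]
Taking $\varphi_j=0$ proves the inequality. If the right side vanishes, then the part of the left side that is linear in the $\varphi_j$ must vanish, which says that $g_j\in\cE_{T_j}$. Applying \eqref{e:IBPv} to $\nabla_{g_j}\varphi$ shows that the thermostat terms in \eqref{e:gen} have mean zero. Since $\nu$ is invariant, \eqref{e:Liouville} follows.
\end{proof}

\subsection{The iteration step}

Let $\bar\cP$ be the algebra generated by $\cP$ and the functionals $\int hu^n$ with $h$ smooth. Given an expression $\Psi\in\bar\cP$, let $\Psi_L\in\cP$ be obtained by replacing $u$ with $S_Lu$ in these functionals. Set $R=1+\|X\|_\sigma$. By \eqref{e:CET}, \eqref{e:Fejer} and the bound $\|h-S_Lh\|_\infty\le C/L$,
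\begin{equation}\label{e:moll}
|\Psi-\Psi_L|\le CR^CL^{-2\sigma},\qquad|\cL\Psi_L|\le CR^CL^{1-\sigma}.
\end{equation}
The derivatives of $\Psi_L$ in smooth directions also converge to those of $\Psi$, with polynomial bounds in $R$. Hence integration by parts formulas extend from $\cP$ to $\bar\cP$.

\begin{lemma}\label{l:brackets}
Assume \eqref{e:Liouville}, and let $h\in\cE_T$. Then
\begin{equation}\label{e:IBPu}
\E\,\partial_h\Psi=\E(\ell_h\Psi)\quad\text{for all }\Psi\in\bar\cP,\qquad\text{where}\quad \ell_h=\tfrac1T\scal{h,D^2u+G(u)} .
\end{equation}
If moreover $f\in\cE_{T'}$ and $g\in\cE_{T''}$ for some $T',T''>0$, then $fgh\in\cE_T$.
\end{lemma}

\begin{proof}
On $\cP$, one has the commutation relations
\[
[\nabla_h,\cL]=\partial_h,\qquad[\partial_h,\cL]=-\nabla_q,\qquad\text{where}\quad q=D^2h+G'(u)h .
\]
Moreover, $\cL$ maps $\cP$ into $\bar\cP$. For $\varphi\in\cP$, \eqref{e:Liouville} and \eqref{e:IBPv} give
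\[
\E\,\partial_h\varphi=\E\nabla_h\cL\varphi=\tfrac1T\E\bigl(\scal{h,v}\cL\varphi\bigr)=-\tfrac1T\E\bigl(\varphi\,\cL\scal{h,v}\bigr)=\E(\ell_h\varphi),
\]
which proves \eqref{e:IBPu}.

We would like to repeat this computation with $\partial_h$ in place of $\nabla_h$. However, $\cL\ell_h$ contains the undefined product $u^2v$, so we work with $\ell_{h,L}=(\ell_h)_L$. For $\Psi\in\bar\cP$,
\begin{align*}
\E\nabla_q\Psi_L&=-\E\,\partial_h\cL\Psi_L=-\E(\ell_h\,\cL\Psi_L)=-\E(\ell_{h,L}\,\cL\Psi_L)+O(L^{1-3\sigma})\\
&=\E(\Psi_L\,\cL\ell_{h,L})+O(L^{1-3\sigma})=\E(\Psi\,\cL\ell_{h,L})+O(L^{1-3\sigma}),
\end{align*}
where we used \eqref{e:moll} twice. Since $\sigma>1/3$, it follows that
\begin{equation}\label{e:limit}
T\,\E\nabla_q\Psi=\lim_{L\to\infty}\E\Bigl(\Psi\bigl(\scal{D^2h,v}+\scal{G'(S_Lu)h,S_Lv}\bigr)\Bigr).
\end{equation}

Set $\partial_f^*=\ell_f-\partial_f$ and $\partial_g^*=\ell_g-\partial_g$, each with its own temperature. By \eqref{e:IBPu}, these are the adjoints of $\partial_f$ and $\partial_g$. They commute with derivatives in $v$. We apply \eqref{e:limit} to $\Psi=\partial_f^*\partial_g^*\varphi$ with $\varphi\in\cP$, and we integrate by parts twice on each side. The left side becomes $6T\,\E\nabla_{fgh}\varphi$. The right side becomes
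\[
6\lim_{L\to\infty}\E\bigl(\varphi\,\scal{h\,S_Lf\,S_Lg,\,S_Lv}\bigr)=6\,\E\bigl(\varphi\,\scal{fgh,v}\bigr).
\]
Thus $fgh\in\cE_T$.
\end{proof}

\subsection{Putting it all together}

\begin{proof}[Proof of Theorems~\ref{t:main} and~\ref{t:second}]
Lemma~\ref{l:energy} and Proposition~\ref{p:Clausius} give $\sum_jJ_j=0$ and $\sum_jJ_j/T_j\ge0$. If all the temperatures coincide, then the first relation shows that equality holds in the second. Since $\mu_T$ is regular and invariant, it remains to show that equality forces all the $T_j$ to equal some $T$, and $\nu$ to equal $\mu_T$.

Assume therefore that equality holds. By Proposition~\ref{p:Clausius} and Lemma~\ref{l:brackets}, the function $h=g_ig_j^2$ belongs to both $\cE_{T_i}$ and $\cE_{T_j}$. Taking $\varphi=\scal{h,v}$ in \eqref{e:IBPv} gives
\[
T_i\|h\|^2=\E\scal{h,v}^2=T_j\|h\|^2 .
\]
Hence $T_i=T_j$ whenever $g_ig_j\not\equiv0$. By Assumption~\ref{a:H}, the $g_j$ have no common zero, so the nonempty open sets $\{g_j\ne0\}$ cover the domain. As the domain is connected, all the $T_j$ are equal to some $T$.

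By Lemma~\ref{l:brackets}, $\cE_T$ now contains all odd monomials in the $g_j$. Both sides of \eqref{e:IBPv} are continuous in $h\in H^1$. Assumption~\ref{a:H} therefore implies that \eqref{e:IBPv}, and hence \eqref{e:IBPu}, holds for every smooth $h$.

Write $X=X_<+X_>$ with $X_<=P_{\le K}X$. We apply the two formulas to products of a compactly supported function of $X_<$ and a bounded cylindrical function of $X_>$. They show that, almost surely, the conditional law of $X_<$ given $X_>$ has a density proportional to
\[
\exp\Bigl(-\frac1T\Bigl(\frac12\|v_<\|^2+\frac12\|Du_<\|^2+\int F(u_<+u_>)\,dx\Bigr)\Bigr).
\]
As $K\to\infty$, we have $u_>\to0$ in $L^4$, and $F$ is bounded from below. By dominated convergence, the conditional expectation of any bounded continuous function of finitely many modes converges almost surely to its integral with respect to $\mu_T$. Taking expectations gives $\nu=\mu_T$.
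\end{proof}

\section{Examples and consequences}\label{s:ex}

\subsection{Verifying the bracket condition}

Take $g_1=2+\cos x$. The span of its odd powers consists of the functions $g_1\,p(g_1^2)$, where $p$ is a polynomial. Both $\cos x$ and $1/g_1$ are smooth functions of $g_1^2\in[1,9]$. The closure of this span in $H^1$ thus contains all polynomials in $\cos x$, and Assumption~\ref{a:H} holds on the interval. In other words, \emph{one Wiener process and one damped direction suffice for Theorem~\ref{t:main}}, for every temperature and every $a$, including the double-well case.

On the circle, add $g_2=\sin x$. The span then also contains the functions $\sin x\,p(g_1^2)$, so it is again dense. For $T_1>T_2$, Theorem~\ref{t:second} gives $J_2=-J_1>0$. Every regular stationary state therefore carries a strictly positive heat flow from the hot bath to the cold one.

The bracket condition cannot simply be dropped. Suppose that we work on the circle, at equal temperatures, and that all the $g_j$ are even. Then the even states form an invariant subspace. Its own Gibbs measure is a second regular invariant measure.

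\subsection{Approach to equilibrium}

\begin{corollary}\label{c:conv}
In the setting of Theorem~\ref{t:main}, the following hold.
\begin{enumerate}
\item If the law of $X_0$ is absolutely continuous with respect to $\mu_T$, then, for every $f\in L^1(\mu_T)$, almost surely $\frac1t\int_0^tf(X_s)\,ds\to\int f\,d\mu_T$.
\item For any initial law, let $\nu_t$ be the average of the laws of $X_s$ over $s\in[0,t]$. If, for some $\sigma>1/3$, every moment of $\|X\|_\sigma$ under $\nu_t$ is bounded in $t\geq 1$, then $\nu_t\to\mu_T$ weakly.
\item For every initial condition in $\cH$, there is a $p$ such that $\frac1t\int_0^t\E\|X_s\|_\cH^p\,ds$ is unbounded as $t\to\infty$.
\end{enumerate}
\end{corollary}

\begin{proof}
The normalised restriction of $\mu_T$ to an invariant set of positive measure is regular and invariant, so it equals $\mu_T$. Hence $\mu_T$ is ergodic, and the first claim is Birkhoff's theorem.

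Bounded sets for $\|\cdot\|_\sigma$ are precompact in $\cX$. In the second claim, the family $(\nu_t)$ is therefore tight. Its limit points are invariant by the Feller property and regular by Fatou's lemma, so they all equal $\mu_T$.

Finally, $\|X\|_{1/2}\le C\|X\|_\cH$. If the third claim failed, then the second claim and Fatou's lemma would show that $\mu_T(\cH)=1$. This is false, since $v$ is a white noise under $\mu_T$.
\end{proof}

The last statement is a form of the ultraviolet catastrophe of classical field theory: a single thermostat already prevents the moments of the energy from remaining bounded.

\end{document}
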